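# Polynomial volume growth and the heat flow on a graph of non-negative Ollivier curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a graph with valence at most $D$ and non-negative Ollivier curvature has polynomial volume growth, of degree at most a universal multiple of $D^2$.

## 1 Introduction and preliminaries

The purpose of this paper is to show that a graph of bounded valence and non-negative Ollivier curvature has polynomial volume growth. On complete Riemannian manifolds with non-negative Ricci curvature this follows from the Bishop–Gromov theorem, and Ollivier asked for a discrete counterpart in [13]. On graphs, polynomial growth has remained a conjecture. Salez [15] excluded expanders. Hutchcroft and Münch [7] bounded the average of $\log\#B(x,r)$ over a finite graph by $\exp(C\sqrt{\log r})$, and Zhou [18] obtained subexponential growth around every vertex. These are the strongest results known to us. We prove in Theorem 4.1 that, if the valence is at most $D$, then
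$$\#B(x,r)\le e^{cD^6}r^{cD^2}$$
for every vertex $x$ and all $r\ge1$, with a universal constant $c$. The curvature may refer to either the physical or the normalized Laplacian.

Our starting point is Weber's proof of the uniqueness of bounded solutions of the heat equation [17, Section 4.4], which has a Riemannian predecessor in [5]. It compares a solution with a barrier that is linear in the distance and in time, using a lower bound for $\Delta d(\cdot,x_0)$ in place of curvature. Non-negative Ollivier curvature is a bound of the same kind for the distance between two moving vertices. Section 2 sets up the maximum principle for such pairs.

In Section 3 we apply a linear barrier to the logarithm of a solution. This gives a Harnack inequality and then a gradient estimate, cf. Theorems 3.1 and 3.3. In Section 4 we deduce that the entropy of the heat kernel grows logarithmically, which implies polynomial growth, and we then reduce the exponent to $cD^2$. As an application, every non-negative harmonic function is constant. For bounded functions this was proved in [8].

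Several ingredients come from earlier work. For two-point maximum principles see [1]. Proposition 2.3 is essentially known, cf. [8, 10, 11, 12]. Harnack inequalities with a power, and their combination with concentration of measure, go back to Wang [16]. Entropy methods for random walks appear in [2, 15, 7, 18]. Lemma 4.4 is a mass transport argument in the spirit of [7], and the induction in Lemma 4.5 resembles the local lemma argument of [14]. For the different notion of Bakry–Émery curvature, volume doubling was recently proved in [6].

Throughout, $G=(V,E)$ is a connected simple graph, finite or infinite, with graph metric $d$ and closed balls $B(x,r)$. We fix $D\ge2$, a measure $m:V\to[1,D]$, and rates $q(x,y)$ that vanish unless $x\sim y$ and satisfy
$$q(x,y)\ge1\quad(x\sim y),\qquad \sum_y q(x,y)\le D,\qquad m(x)q(x,y)=m(y)q(y,x).$$
The Laplacian is
$$\Delta f(x)=\sum_{y}q(x,y)\big(f(x)-f(y)\big).$$
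On a graph of valence at most $D$, the choice $q=1$, $m=1$ gives the physical Laplacian. The choice $q(x,y)=D/\deg x$, $m=\deg$ gives $D$ times the normalized Laplacian. We write $|A|=\sum_{x\in A}m(x)\ge\#A$, and $\operatorname{Lip}f$ for the Lipschitz constant of $f$.

The heat semigroup is
$$P_t=e^{-t\Delta}=e^{-Dt}\sum_{k\ge0}\frac{t^k}{k!}(D-\Delta)^k,\qquad P_tf(x)=\sum_yp(t,x,y)f(y). \tag{1}$$
The matrix $D-\Delta$ is non-negative with row sums $D$. Hence $p(t,x,\cdot)$ is a probability measure, $m(x)p(t,x,y)=m(y)p(t,y,x)$, and
$$e^{-Dt}\frac{t^n}{n!}\le p(t,x,y)\le\frac{(Dt)^n}{n!},\qquad n=d(x,y). \tag{2}$$

Let $\ell_x$ be the probability measure on $B(x,1)$ with $\ell_x(y)=q(x,y)/(2D)$ for $y\ne x$. Let $\mathcal W(\ell_x,\ell_y)$ be the smallest mean distance under a coupling of $\ell_x$ and $\ell_y$. **We always assume that $G$ has non-negative Ollivier curvature** [12], that is,
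$$\mathcal W(\ell_x,\ell_y)\le1\qquad(x\sim y).$$
For the normalized Laplacian, $\ell_x$ is one step of the lazy simple random walk. The condition is equivalent to the non-negativity of the curvature of [9, 11], cf. [3].

The letter $c$ denotes universal constants. Unless stated otherwise, $C$ denotes constants depending only on $D$. Both may change from line to line.

## 2 Maximum principle and curvature

For a function $Z$ on $[0,T]\times V\times V$ we put
$$Z^*(t,x,y)=\max\{Z(t,x',y')-Z(t,x,y):x'\in B(x,1),\ y'\in B(y,1)\}\ge0.$$

**Theorem 2.1.** *Let $Z$ be bounded from above and differentiable in $t$, with $Z(0,\cdot,\cdot)\le0$. Suppose there is $L\ge0$ such that $\partial_tZ\le LZ^*$ wherever $Z>0$. Then $Z\le0$.*

*Proof.* Fix $x_0\in V$ and $\varepsilon>0$, and let
$$v=Z-\varepsilon\big(d(x,x_0)+d(y,x_0)+(2L+1)t\big).$$
This function is negative for $(x,y)$ outside a finite set. If it were positive somewhere, it would attain its maximum at a point with $t>0$ and $Z>0$. There $\partial_tZ\ge(2L+1)\varepsilon$ and $Z^*\le2\varepsilon$, a contradiction. So $v\le0$, and we let $\varepsilon\to0$. ∎

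For $Z$ independent of $y$, this contains the usual comparison principle for bounded sub- and supersolutions of $\partial_tu+\Delta u=0$. Curvature enters only through the next lemma.

**Lemma 2.2.** *Let $x\ne y$, and let $y^*\sim y$ satisfy $d(x,y^*)=d(x,y)-1$. Put $\delta(x',y')=d(x',y')-d(x,y)$. There is a function $\pi\ge0$ on $B(x,1)\times B(y,1)$ such that*

(a) *$\sum_{y'}\pi(x',y')=q(x,x')$ for $x'\ne x$, and $\sum_{x'}\pi(x',y')=q(y,y')$ for $y'\ne y$,*

(b) *$\sum\pi\le2D$ and $\sum\pi\delta\le0$,*

(c) *$\pi(x,y^*)\ge1$.*

*Proof.* The triangle inequality gives $\mathcal W(\ell_x,\ell_y)\le d(x,y)$. Multiply an optimal coupling by $2D$ and discard its mass at $(x,y)$. This gives (a) and $\sum\pi\delta\le0$.

For every $x'\sim x$, remove the mass at $(x',y^*)$ and add that amount to each of $(x',y)$ and $(x,y^*)$. This preserves (a). It does not increase $\sum\pi\delta$, because $\delta(x',y)-1\le\delta(x',y^*)$. Now $\pi(x,y^*)=q(y,y^*)\ge1$. Finally, (a) and $\pi(x,y)=0$ imply $\sum\pi\le2D$. ∎

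Note that $|\delta|\le2$. In sums against $\pi$ we abbreviate $Z(t,x',y')$ by $Z'$. We also use the function $\Upsilon(s)=e^s-1-s$.

**Proposition 2.3.** *Let $f$ be bounded and $t>0$.*

(a) *$\operatorname{Lip}P_tf\le\operatorname{Lip}f$.*

(b) *If $0\le f\le1$, then $\operatorname{Lip}P_tf\le t^{-1/2}$.*

(c) *If $\operatorname{Lip}f\le\lambda\le1$, then $P_te^f\le\exp(P_tf+D\lambda^2t)$.*

*Proof.* Let $u=P_tf$ and $Z=u(t,y)-u(t,x)-\omega(t,d(x,y))$, where $\omega\ge0$ and $\omega(t,0)=0$. For $n=d(x,y)\ge1$, Lemma 2.2 gives
$$\partial_tZ\le2DZ^*+\sum\pi\big(\omega(t,n+\delta)-\omega(t,n)\big)-\partial_t\omega(t,n). \tag{3}$$
With $\omega=n\operatorname{Lip}f$, part (a) follows from Theorem 2.1.

For (b), let $\omega$ be the bounded solution of the heat equation on $\mathbb Z$, with unit rates and initial value $\operatorname{sign}n$. Let $k_t$ be the heat kernel of $\mathbb Z$. For $n\ge1$,
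$$s:=\omega(t,n+1)-\omega(t,n)=k_t(n)+k_t(n+1)\ge0.$$
The second difference of $\omega$ is $\partial_t\omega=k_t(n+1)-k_t(n-1)$, which is non-positive by the reflection principle. So $\omega(t,\cdot)$ is concave on the non-negative integers, and $\omega(t,n+\delta)-\omega(t,n)\le s\delta$. For $\delta=-1$ the left side equals $s\delta+\partial_t\omega$. By Lemma 2.2(b) and (c), the sum in (3) is at most $\partial_t\omega$. Hence $Z\le0$, and
$$\operatorname{Lip}P_tf\le\omega(t,1)\le2k_t(0)=\frac1\pi\int_{-\pi}^{\pi}e^{-4t\sin^2(\xi/2)}\,d\xi\le t^{-1/2}.$$

For (c), put $v=\exp(u+D\lambda^2t)$. By (a) and the bound $\Upsilon(s)\le s^2$ for $|s|\le1$,
$$(\partial_t+\Delta)v(t,x)=v(t,x)\Big(D\lambda^2-\sum_yq(x,y)\Upsilon\big(u(t,y)-u(t,x)\big)\Big)\ge0.$$
The comparison principle completes the proof. ∎

## 3 Heat equation

We set $Q=17D$ for the rest of the paper.

### 3.1 A Harnack inequality

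**Theorem 3.1.** *Let $x,y\in V$ and $t>0$.*

(a) *If $W,\lambda>0$, $\lambda^2t\ge4W$ and $e^{-W}\le f\le1$, then*
$$(P_tf(x))^Q\le e^{\lambda d(x,y)}P_tf(y).$$

(b) *If $0\le f\le1$, then*
$$(P_tf(x))^{2Q}\le e^{2+4d(x,y)^2/t}P_tf(y).$$

*Proof.* (a) The semigroup preserves the bounds on $f$, so it suffices to treat the time $T=4W/\lambda^2$. Put $w=-\log P_tf\in[0,W]$, and for $0\le t\le T$ consider
$$Z(t,x,y)=w(t,y)-Qw(t,x)-\Big(\lambda d(x,y)+W-\frac{\lambda^2t}4\Big).$$
Then $Z$ is bounded from above, and $Z\le0$ if $t=0$ or $x=y$.

Let $x\ne y$, and write $a=w(t,x')-w(t,x)$ and $b=w(t,y')-w(t,y)$. By Lemma 2.2(a),
$$\partial_tZ=\frac{\lambda^2}4+\sum\pi\big[1-e^{-b}-Q(1-e^{-a})\big].$$
We have $b=Qa+\lambda\delta+(Z'-Z)$, and $1-e^{-b}$ is concave in $b$. Therefore
$$\partial_tZ\le\frac{\lambda^2}4+\sum\pi\,\Phi+2De^{QW+2\lambda}Z^*,\qquad \Phi=1-e^{-Qa-\lambda\delta}-Q(1-e^{-a}).$$

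The weighted arithmetic-geometric mean inequality gives
$$Qe^{-a}\le e^{-Qa-\lambda\delta}+(Q-1)e^{\lambda\delta/(Q-1)}.$$
The power series of $\Upsilon$ shows that $\Upsilon(s\lambda)\le s^2\Upsilon(\lambda)$ for $|s|\le1$. Thus, for every pair $(x',y')$,
$$\Phi\le\lambda\delta+(Q-1)\Upsilon\Big(\frac{\lambda\delta}{Q-1}\Big)\le\lambda\delta+\frac{4\Upsilon(\lambda)}{Q-1}.$$
For the pair $(x,y^*)$ we have $a=0$ and $\delta=-1$, so that $\Phi=\lambda\delta-\Upsilon(\lambda)$. Lemma 2.2(b) and (c) now yield
$$\sum\pi\,\Phi\le-\Big(1-\frac{8D}{Q-1}\Big)\Upsilon(\lambda)\le-\frac{\lambda^2}4.$$
By Theorem 2.1 we get $Z\le0$. At $t=T$ this is the claim.

(b) We may assume $P_tf(x)=e^{-A}>0$. Let $n=d(x,y)$, $W=2QA+4n^2/t+2$ and $\lambda=2\sqrt{W/t}$. Apply (a) to $\max(f,e^{-W})$. Since $\lambda n\le W/2+2n^2/t$, we obtain
$$P_tf(y)+e^{-W}\ge e^{-QA-\lambda n}\ge e^{1-W}.$$
Hence $P_tf(y)\ge e^{-W}$. ∎

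**Corollary 3.2.** *For every finite $S\subset V$, every $x\in V$ and all $R,t>0$,*
$$|B(x,R)|\,\big(P_t1_S(x)\big)^{2Q}\le e^{2+4R^2/t}\,|S|.$$

*Proof.* Sum Theorem 3.1(b) over $y\in B(x,R)$ with weights $m(y)$, and use $\sum_ym(y)P_t1_S(y)=|S|$. ∎

### 3.2 A gradient estimate

The bound in Proposition 2.3(b) does not improve where the solution is small. The next theorem supplies this improvement and keeps the factor $t^{-1/2}$.

**Theorem 3.3.** *For every $\alpha\in[0,1)$ there is a constant $C_\alpha$, depending only on $\alpha$ and $D$, such that*
$$|P_tf(x)-P_tf(y)|\le\frac{C_\alpha}{\sqrt t}\max\{P_tf(x),P_tf(y)\}^\alpha$$
*whenever $0\le f\le1$, $t>0$ and $x\sim y$.*

The proof cuts the solution at a suitable height shortly before time $t$. We first show that the part above this height contributes very little. Set
$$\beta=\frac1{4Q},\qquad\theta=\frac8\beta,\qquad\gamma=\frac1{32D\theta}.$$

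**Lemma 3.4.** *Let $0\le f\le1$ and $3\le W\le t/(8\theta^2)$. Put $g=(P_{(1-\gamma)t}f-e^{-\beta W})_+$. If $P_tf(x)\le e^{-W}$, then*
$$P_{\gamma t}g(x)\le e^{-2W/\beta}.$$

*Proof.* Let $F=P_{(1-\gamma)t}\max(f,e^{-W})$ and $\lambda=\sqrt{8W/t}$, and define
$$h(y)=\inf_{z\in V}\big(\log F(z)+\lambda d(y,z)\big).$$
This function is bounded and $\lambda$-Lipschitz. Since $\gamma\le1/2$, Theorem 3.1(a) gives
$$Q\log F\le h\le\log F.$$
By Jensen's inequality,
$$P_{\gamma t}h(x)\le\log P_{\gamma t}F(x)\le\log2-W\le-\tfrac34W.$$
As $\theta\lambda\le1$, Proposition 2.3(c) applies to $\theta h$ and yields
$$P_{\gamma t}e^{\theta h}(x)\le\exp\big(-\tfrac34\theta W+8D\theta^2\gamma W\big)=e^{-\theta W/2}.$$
Where $g>0$, we have $h\ge Q\log F>-W/4$. Since $g\le1$, it follows that $g\le e^{\theta h+\theta W/4}$ everywhere. Hence $P_{\gamma t}g(x)\le e^{-\theta W/4}=e^{-2W/\beta}$. ∎

*Proof of Theorem 3.3.* The case $\alpha=0$ is Proposition 2.3(b). We show that the assertion for $\alpha$ implies the assertion for $\alpha'=\beta+(1-\beta)\alpha$. This suffices, because the resulting exponents tend to $1$ and the assertion for one exponent implies it for all smaller ones.

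Fix $T$, and let $K$ be the best constant for the exponent $\alpha'$, over all $f$, all edges and all $t\le T$. Given $f$, $x\sim y$ and $t\le T$, write
$$M=\max\{P_tf(x),P_tf(y)\},\qquad \Gamma=\sqrt t\,|P_tf(x)-P_tf(y)|.$$
Since $\Gamma\le\sqrt t\,M$, we have $K\le\sqrt T<\infty$. We may assume $M=e^{-W}>0$, and we distinguish three cases.

If $M>\sqrt\gamma/2$, Proposition 2.3(b) gives $\Gamma\le1\le2\gamma^{-1/2}M^{\alpha'}$.

If $t<8\theta^2W$, then
$$\Gamma\le\theta\sqrt{8W}\,e^{-(1-\alpha')W}M^{\alpha'}\le\theta\sqrt{8/(1-\alpha')}\,M^{\alpha'}.$$

In the remaining case $M\le\sqrt\gamma/2$, so $W\ge3$, and Lemma 3.4 applies at both $x$ and $y$. We decompose
$$P_{(1-\gamma)t}f=M^\beta f_1+g,\qquad f_1=\min\{1,M^{-\beta}P_{(1-\gamma)t}f\}.$$
At both vertices, $P_{\gamma t}f_1\le M^{1-\beta}$ and $P_{\gamma t}g\le M^{2/\beta}$. Apply the assertion for $\alpha$ to $f_1$, and the definition of $K$ to $g$. Since $\alpha'\ge\beta$, this gives
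$$\Gamma\le\gamma^{-1/2}\big(C_\alpha M^{\alpha'}+KM^2\big)\le\Big(\gamma^{-1/2}C_\alpha+\frac K2\Big)M^{\alpha'}.$$

Taking the supremum over all three cases and using $K<\infty$, we find
$$K\le\max\Big\{2\gamma^{-1/2},\ \theta\sqrt{8/(1-\alpha')},\ 2\gamma^{-1/2}C_\alpha\Big\}.$$
This bound does not depend on $T$. ∎

## 4 Volume growth

**Theorem 4.1.** *There is a universal constant $c$ such that*
$$|B(x,r)|\le e^{cD^6}r^{cD^2}\qquad(x\in V,\ r\ge1).$$

We first prove a polynomial bound with an unspecified exponent and then show that any such bound improves itself.

### 4.1 Entropy of the heat kernel

**Lemma 4.2.** *Let $x\sim y$, $t\ge1$, $\mu=p(t,x,\cdot)$ and $\nu=p(t,y,\cdot)$. Then*
$$\sum_z\nu(z)\log\frac{\nu(z)}{\mu(z)}\le\frac Ct.$$

*Proof.* Put $\sigma=\max(\mu,\nu)$ and $\varphi=|\mu-\nu|/\sigma$. For $s>0$, apply Theorem 3.3 with $\alpha=3/4$ to the indicator of $A=\{\varphi\ge s,\ \nu\ge\mu\}$:
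$$s\,\nu(A)\le\nu(A)-\mu(A)\le Ct^{-1/2}\nu(A)^{3/4}.$$
The same holds with $\mu$ and $\nu$ interchanged. Therefore
$$\sigma(\{\varphi\ge s\})\le\min\{2,\,Cs^{-4}t^{-2}\}. \tag{4}$$
Integration against $2s\,ds$ gives $\sum\sigma\varphi^2\le C/t$.

The sum to be estimated equals $\sum(\nu\log(\nu/\mu)-\nu+\mu)$. Where $\nu\le2\mu$, the summand is at most $(\nu-\mu)^2/\mu\le2\sigma\varphi^2$. These vertices contribute at most $C/t$.

On $S=\{\nu>2\mu\}$ the summand is at most $\nu\log(\nu/\mu)$, and (4) gives $\nu(S)\le Ct^{-2}$. The set $S_s=\{\nu\ge e^s\mu\}$ satisfies $\mu(S_s)\le e^{-s}$, so Theorem 3.1(b) gives $\nu(S_s)^{2Q}\le e^{6-s}$. Consequently $\sum_S\nu\log^2(\nu/\mu)\le C$. By the Cauchy–Schwarz inequality, $S$ contributes at most $C\nu(S)^{1/2}\le C/t$. ∎

**Proposition 4.3.** *For every $x\in V$, $t\ge1$ and $r\ge2$,*
$$\max_zp(t,x,z)\ge(et)^{-C}\qquad\text{and}\qquad|B(x,r)|\le r^C.$$

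*Proof.* Let $H(t,x)=-\sum_zp(t,x,z)\log p(t,x,z)$. A sphere of radius $n$ has at most $D^n$ vertices. By (2), this series and its termwise time derivative therefore converge uniformly for $t\in[1,T]$, with bounds depending only on $D$ and $T$. In particular, $H(1,\cdot)\le C$.

The heat equation in the variable $x$ and Lemma 4.2 give, for $t\ge1$,
$$(\partial_t+\Delta)H(t,x)=\sum_yq(x,y)\sum_zp(t,y,z)\log\frac{p(t,y,z)}{p(t,x,z)}\le\frac Ct.$$
By the comparison principle, $H(t,x)\le C(1+\log t)$. The first claim follows from $\max_zp(t,x,z)\ge e^{-H(t,x)}$. For the second, use Corollary 3.2 with $R=r$, $t=r^2$ and $S$ consisting of a maximizing vertex. ∎

### 4.2 The exponent

Let $\varepsilon=1/300$. For an integer $\rho\ge1$ and $z\in V$, put
$$t_\rho=(\varepsilon\rho/D)^2,\qquad f_z=\min\{d(z,\cdot),\rho\},\qquad\Theta_\rho(z)=\rho^{-1}P_{t_\rho}f_z(z).$$
Proposition 2.3(a) and $|f_z-f_{z'}|\le d(z,z')$ show that $\operatorname{Lip}\Theta_\rho\le2/\rho$. If $\Theta_\rho(z)\le1/2$, then $P_{t_\rho}1_{B(z,\rho)}(z)\ge1/2$, and Corollary 3.2 gives
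$$\log_2|B(z,R)|\le\log_2|B(z,\rho)|+cD^2(R/\rho)^2\qquad(R\ge\rho). \tag{5}$$

We look for a vertex at which this holds on all dyadic scales up to a given one. For $g\ge0$, write $\|g\|=\sum_xm(x)g(x)$ and $g^{[\rho]}(x)=\max_{B(x,\rho)}g$.

**Lemma 4.4.** *Every finitely supported $g\ge0$ satisfies $\|g\,\Theta_\rho\|\le2\varepsilon\|g^{[\rho]}\|$.*

*Proof.* By reversibility and summation by parts,
$$m(z)P_s\Delta f_z(z)=\frac12\sum_{x,y}m(x)q(x,y)\big(p(s,x,z)-p(s,y,z)\big)\big(f_z(x)-f_z(y)\big).$$
For $x\sim y$, the last factor has modulus at most $1$ and vanishes unless $d(x,z)\le\rho$. Proposition 2.3(b) gives $\sum_z|p(s,x,z)-p(s,y,z)|\le2s^{-1/2}$. Hence
$$\sum_zm(z)g(z)\,|P_s\Delta f_z(z)|\le Ds^{-1/2}\|g^{[\rho]}\|.$$
Since $f_z(z)=0$, we have $\rho\,\Theta_\rho(z)=-\int_0^{t_\rho}P_s\Delta f_z(z)\,ds$. Integration in $s$ proves the claim. ∎

**Lemma 4.5.** *Let $A\ne\emptyset$ be finite and let $J\ge0$ be an integer with*
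$$|\{x:d(x,A)\le2^{J+1}\}|\le2|A|.$$
*Then there is a vertex $z$ with $d(z,A)\le2^J$ and $\Theta_{2^j}(z)\le1/2$ for all $j=0,\dots,J$.*

*Proof.* Define
$$S_j=\{\Theta_{2^j}>1/4\},\qquad\chi_j=\min\{1,(2-4\Theta_{2^j})_+\}.$$
Then $\chi_j=1$ outside $S_j$, and $\operatorname{Lip}\chi_j\le8\cdot2^{-j}$. Starting from $g_{J+1}=(1-2^{-J}d(\cdot,A))_+$, let $g_j=g_{j+1}\chi_j$. Put
$$a_j=\|g_j\|,\qquad b_j=\|g_{j+1}1_{S_j}\|.$$
We have $a_{J+1}\ge|A|$ and $a_j\ge a_{j+1}-b_j$. It suffices to prove $b_j\le a_{j+1}/3$ for $j=J,\dots,0$. Indeed, this gives $a_0>0$, and any vertex with $g_0(z)>0$ has the required properties.

Suppose the inequality holds for all indices larger than $j$. Then $a_{i+1}\le(3/2)^{i-j}a_{j+1}$ for $j\le i\le J$. Let $\rho=2^j$. All factors of $g_{j+1}=g_{J+1}\chi_J\cdots\chi_{j+1}$ lie in $[0,1]$, so telescoping gives
$$g_{j+1}^{[\rho]}-g_{j+1}\le\big(g_{J+1}^{[\rho]}-g_{J+1}\big)+\sum_{i=j+1}^Jg_{i+1}\big(\chi_i^{[\rho]}-\chi_i\big).$$
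The first term on the right is at most $2^{j-J}$ and is supported in a set of measure at most $2|A|$. Moreover, $\chi_i^{[\rho]}-\chi_i\le8\cdot2^{j-i}1_{S_i}$. Therefore
$$\|g_{j+1}^{[\rho]}\|\le a_{j+1}+2\cdot2^{j-J}a_{J+1}+8\sum_{i=j+1}^J2^{j-i}b_i\le\Big(3+\frac83\sum_{l\ge1}(3/4)^l\Big)a_{j+1}=11a_{j+1}.$$
Lemma 4.4 now gives
$$b_j\le4\|g_{j+1}\Theta_\rho\|\le88\varepsilon\,a_{j+1}\le a_{j+1}/3.$$
This completes the induction. ∎

*Proof of Theorem 4.1.* Fix $x$ and put $v_k=\log_2|B(x,2^k)|$ for $k\ge0$. We claim that, with $N=cD^2\ge1$,
$$v_k\le N\big(k+1+(v_{k+1}-v_k)^2\big). \tag{6}$$

Let $r=2^k$ and $n=\lfloor v_{k+1}-v_k\rfloor+1$. If $r<2n$, then (6) follows from $|B(x,r)|\le D(D+1)^r$. Otherwise, let $J\ge0$ be maximal with $2^{J+1}n\le r$. The balls
$$A_i=B(x,r+2^{J+1}i),\qquad0\le i\le n,$$
satisfy $|A_n|\le|B(x,2r)|\le2^n|A_0|$. So $|A_{i+1}|\le2|A_i|$ for some $i<n$. Lemma 4.5, applied to $A_i$, provides a vertex $z\in B(x,2r)$ at which (5) holds for $\rho=1,2,\dots,2^J$.

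We use (5) with $R=2\rho$ for $\rho<2^J$, and with $R=3r$ for $\rho=2^J$. Since $2^J>r/(4n)$, this gives
$$v_k\le\log_2|B(z,3r)|\le\log_2|B(z,1)|+cD^2(4J+144n^2).$$
As $J\le k$, the claim (6) follows.

Now let $s_k=v_k-N(k+1)$, and suppose that $s_k\ge4N^3$ for some $k$. By (6), we have $v_{k+1}-v_k\ge\sqrt{s_k/N}\ge2N$, and so $s_{k+1}\ge s_k+N$. By induction $s_k\to\infty$, and (6) then forces $v_{k+1}-v_k\to\infty$. This contradicts Proposition 4.3, by which $v_k$ grows at most linearly.

Hence $v_k\le N(k+1)+4N^3$ for every $k$. For arbitrary $r\ge1$, the choice $k=\lceil\log_2r\rceil$ gives $|B(x,r)|\le2^{4N^3+2N}r^N$. ∎

### 4.3 Random walk and harmonic functions

**Corollary 4.6.**

(a) *If $t\ge2$ and $d(x,y)\le\sqrt t$, then $p(t,x,y)\ge t^{-C}$.*

(b) *If $t\ge2$, then $\sum_yp(t,x,y)\,d(x,y)^2\le Ct\log t$ for every $x$.*

(c) *Every $h\ge0$ with $\Delta h=0$ is constant.*

*Proof.* (a) Reversibility gives $p(t,y,y)\ge D^{-1}\max_zp(t/2,y,z)^2$. Combine Proposition 4.3 with Theorem 3.1(b) for $f=1_{\{y\}}$.

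(b) The Markov kernel $\Pi=1-\Delta/D$ is reversible and moves along at most one edge per step. The Carne–Varopoulos bound [4] states that such a kernel satisfies
$$\Pi^n(x,y)\le2\sqrt{m(y)/m(x)}\,e^{-d(x,y)^2/(2n)}\qquad(n\ge1).$$
The measure $\Pi^n(x,\cdot)$ is supported in $B(x,n)$. By Theorem 4.1, it gives mass at most $n^{-2}$ to the set $\{d(x,\cdot)^2>Cn\log(n+1)\}$ when $C$ is large. Its second moment is therefore at most $Cn\log(n+1)$. By (1), it remains to average over a Poisson variable $n$ with mean $Dt$.

(c) Formula (1) gives $P_th=h$. Thus $h(x)\ge p(t,x,z)h(z)$, and by (a) the function $h$ grows at most polynomially. Fix $x\sim y$ and let $M=\max\{h(x),h(y)\}$. By (1) again, there is $L>0$ such that $P_t(h^2)\le t^L$ at $x$ and $y$ for all large $t$. Put $S=t^{L+1}$ and write
$$h=\int_0^S1_{\{h>s\}}\,ds+(h-S)_+.$$
At both vertices, $P_t1_{\{h>s\}}\le M/s$ and $0\le P_t(h-S)_+\le P_t(h^2)/S\le1/t$. Theorem 3.3 yields
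$$|h(x)-h(y)|\le\frac{C_\alpha M^\alpha}{1-\alpha}\,t^{(L+1)(1-\alpha)-1/2}+\frac1t.$$
Choose $\alpha$ so that the exponent is negative, and let $t\to\infty$. ∎

The lattice $\mathbb Z^k$ has valence $2k$ and non-negative curvature, so the exponent in Theorem 4.1 cannot be smaller than $\lfloor D/2\rfloor$. Some bound on $m$ is also necessary. On $\mathbb Z$, the rates $q(n,n+1)=2$ and $q(n,n-1)=1$ have non-negative curvature and are reversible for $m(n)=2^n$.

Our argument does not determine whether the best exponent is linear in $D$. It also gives volume doubling only at the vertices selected in Lemma 4.5. Doubling at every vertex, which holds for Bakry–Émery curvature by [6], is not proved here.

## References

[1] B. Andrews, *Moduli of continuity, isoperimetric profiles, and multi-point estimates in geometric heat equations*, Surv. Differ. Geom. 19 (2015).

[2] I. Benjamini, H. Duminil-Copin, G. Kozma and A. Yadin, *Disorder, entropy and harmonic functions*, Ann. Probab. 43 (2015).

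[3] D. Bourne, D. Cushing, S. Liu, F. Münch and N. Peyerimhoff, *Ollivier–Ricci idleness functions of graphs*, SIAM J. Discrete Math. 32 (2018).

[4] T. K. Carne, *A transmutation formula for Markov chains*, Bull. Sci. Math. 109 (1985).

[5] J. Dodziuk, *Maximum principle for parabolic inequalities and the heat flow on open manifolds*, Indiana Univ. Math. J. 32 (1983).

[6] Q. Guo, X. Huang and Y. C. Huang, *Nonnegative Bakry–Émery curvature on bounded-degree graphs implies volume doubling and Poincaré inequalities*, arXiv:2607.15522.

[7] T. Hutchcroft and F. Münch, *Bounded-degree graphs of non-negative Ollivier–Ricci curvature have subexponential growth and diffusive random walk*, arXiv preprint, 2025.

[8] J. Jost, F. Münch and C. Rose, *Liouville property and non-negative Ollivier curvature on graphs*, arXiv preprint, 2019.

[9] Y. Lin, L. Lu and S.-T. Yau, *Ricci curvature of graphs*, Tohoku Math. J. 63 (2011).

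[10] F. Münch, *Non-negative Ollivier curvature on graphs, reverse Poincaré inequality, Buser inequality, Liouville property, Harnack inequality and eigenvalue estimates*, J. Math. Pures Appl. 170 (2023).

[11] F. Münch and R. K. Wojciechowski, *Ollivier Ricci curvature for general graph Laplacians: heat equation, Laplacian comparison, non-explosion and diameter bounds*, Adv. Math. 356 (2019).

[12] Y. Ollivier, *Ricci curvature of Markov chains on metric spaces*, J. Funct. Anal. 256 (2009).

[13] Y. Ollivier, *A survey of Ricci curvature for metric spaces and Markov chains*, Adv. Stud. Pure Math. 57 (2010).

[14] Y. Peres and W. Schlag, *Two Erdős problems on lacunary sequences: chromatic number and Diophantine approximation*, Bull. Lond. Math. Soc. 42 (2010).

[15] J. Salez, *Sparse expanders have negative curvature*, Geom. Funct. Anal. 32 (2022).

[16] F.-Y. Wang, *Logarithmic Sobolev inequalities on noncompact Riemannian manifolds*, Probab. Theory Related Fields 109 (1997).

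[17] A. Weber, *Analysis of the physical Laplacian and the heat flow on a locally finite graph*, J. Math. Anal. Appl. 370 (2010), arXiv:0801.0812.

[18] C. Zhou, *Pointwise subexponential growth and near-diffusive displacement on bounded-degree graphs with non-negative Ollivier–Ricci curvature*, arXiv:2607.27162.
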